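# The consistency strength of Bounded Martin's Maximum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use Σ₁ reflection to bound small hulls of the core model in the mouse order, and thereby determine the consistency strength of Bounded Martin's Maximum.

**Theorem:** *The following are equiconsistent: (i) BMM; (ii) BMM⁺⁺; (iii) there is an inaccessible limit of strong cardinals.*

The main work is in the lower bound:

**Theorem:** *Assume BMM, and that there is no sharp for a proper class of strong cardinals. Then $\omega_2^V$ is a limit of strong cardinals in $K$.*

## 1 Introduction

A bounded forcing axiom says that $H(\omega_2)$ already satisfies every Σ₁ statement that a forcing from a given class could make true [1]. For proper and for semiproper forcing the exact cost is a reflecting cardinal [6]. The class of *ssp* forcings, those preserving stationary subsets of $\omega_1$, is different. Its bounded axiom is BMM, and BMM⁺⁺ is the version allowing a predicate for $NS_{\omega_1}$. The best lower bound we know of is:

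**Theorem** (Schindler [11]) *If BMM holds, every set belongs to an inner model with a strong cardinal.*

Woodin's upper bounds lie beyond infinitely many Woodin cardinals (see [15, Theorem 10.99]). Schindler conjectured in [11] that BMM yields an inner model with a Woodin cardinal, and remarked that even $0^{\P}$ was not known to follow. Zoble [17] records the related question of $\Delta^1_2$ determinacy. The conjecture holds if one also assumes a precipitous ideal on $\omega_1$ [2].

Write $0^{\rm hg}$ for "zero hand-grenade", the sharp for a proper class of strong cardinals [10]. We prove:

**Theorem 2.11** *Assume BMM and $\neg0^{\rm hg}$. Then $\omega_2^V$ is an inaccessible limit of strong cardinals in $K$.*

**Theorem 3.7** *BMM, BMM⁺⁺ and the existence of an inaccessible limit of strong cardinals are equiconsistent.*

The guiding idea is Welch's [14]: what is Σ₁-definable at a cardinal is governed by the mouse order on small mice. When that order is short, a bound for it makes complicated notions Σ₁ ([14], Lemma 2.9 and Theorem 3.3). Likewise, a long enough segment of $K$ used as a parameter identifies the extenders on a strong cardinal ([14], Lemma 2.10).

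Here we show that a level of $K|\omega_2$ bounds the relevant hulls of $K$. With that parameter, a Σ₁ formula can certify a function on $\omega_1$ which bounds these hulls pointwise. If the strong cardinals of $K$ are bounded in $\omega_2$, BMM lowers any such function on a club, which is impossible.

Descent modulo clubs is Schindler's strategy in [11]. Lemmata 2.8 and 2.9 use devices from the covering lemma [8]. Playing divergent cofinalities against a projecting mouse is familiar from mutual stationarity [4]. The iteration in Section 3 is modelled on Magidor iterations [5] and on Shelah's iterations with pure and apure supports [12].

Note: until Section 3 we assume $\neg0^{\rm hg}$, and $\omega_1,\omega_2$ are those of $V$.

### 1.1 Mice below $0^{\rm hg}$

Premice are Jensen indexed, as in [10], [16]. $M\|\nu$ and $M|\nu$ are $M$ cut at $\nu$, with and without the top extender. Both are *levels* of $M$. We call $M|\nu$ a *cardinal segment* if $\nu$ is a cardinal of $M$. An extender $E$ has index $lh(E)$ and sends its critical point to $\lambda(E)$.

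A mouse has a degree $n$. It is $n$-sound and iterable for stacks of normal trees, where one may pass to a level between trees. Passive mice have degree 0 unless otherwise specified. An *embedding* is a weak $n$-embedding. Trees are normal. A tree is *simple* if its main branch does not drop, and *above* $\eta$ if its critical points are $\ge\eta$. Its *indices* are those of the extenders it uses.

We say $\kappa$ is *strong up to* $\lambda$ if extenders with critical point $\kappa$ have indices cofinal in $\lambda$. It is *strong* in $M$ if this holds for $\lambda=On\cap M$. In $K$ this implies that $\kappa$ is strong in the usual sense, and a cardinal strong up to a strong cardinal is strong.

Put $M\le^*M'$ if $M$ embeds into a level of an iterate of $M'$. Put $M<^*M'$ if moreover the level is proper or the iteration drops in model. By copying, these relations compose in the expected way and $<^*$ is wellfounded.

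Besides the comparison and Dodd–Jensen lemmata, we quote the following. See [10], [16], and also [13, §8], [9].

**Fact 1.1**

(a) *If a tree uses $E$, no later model has an extender with index above $lh(E)$ and critical point in $[\mathrm{crit}(E),\lambda(E))$.*

(b) *Let $F$ be the top extender of a mouse $M$, with critical point $\kappa$. The cardinals strong up to $\kappa$ are bounded in $\kappa$, and $F$ has no whole proper initial segment. Also $\kappa$ is strong up to every $M$-cardinal $\lambda$ with $\kappa^{+M}<\lambda\le\rho_1(M)$.*

(c) *If $M$ is $n$-sound, $\lambda<\rho_n(M)$ is an $M$-cardinal, and $M=\mathrm{Hull}_{n+1}(\lambda\cup q)$ with $q$ finite, then $\mathrm{cf}(\lambda^{+M})=\mathrm{cf}(\rho_n(M))$.*

By (a), trees are almost linear. If $E$ is applied to the first model, the main branch begins with a critical point $\le\mathrm{crit}(E)$. Cofinal branches are unique, so iterability is decided by countable substructures. It is absolute for forcing extensions and for transitive ZFC⁻ models containing $\omega_1$. Thus being a mouse is Σ₁ in the parameter $\omega_1$.

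From (b) we have:

(1) *Let $\lambda$ be a limit cardinal of a passive mouse $N$, and consider a tree on $N$ with indices above $\lambda$. If one of its models has an extender $E$ with $\mathrm{crit}(E)<\lambda<lh(E)$, then $\mathrm{crit}(E)$ is strong up to $\lambda$ in $N$.*

**Fact 1.2**

(a) *$K$ is iterable and unchanged by set forcing. For $K$-cardinals $\lambda\ge\omega_2$, $\mathrm{cf}(\lambda^{+K})\ge|\lambda|$.*

(b) *In a comparison with $K$, a set mouse iterates simply to a level of an iterate of $K$. If the mouse has size $\le\omega_1$, this takes fewer than $\omega_2$ steps.*

(c) *If $j:K\to W$ is elementary and $W$ is iterable, then $K$ and $W$ coiterate simply to a common model, and the maps $i$ and $k$ satisfy $i=k\circ j$.*

### 1.2 Extenders over $K$

**Lemma 1.3** *Let two mice with a common cardinal segment of height $\eta$ coiterate simply to a common model. If the two maps agree on bounded subsets of $\eta$, no extender with critical point below $\eta$ is used.*

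**Proof:** Otherwise one main branch begins with such an extender, and hence both do. These first extenders are compatible, so equal by 1.1(b). This cannot happen in a comparison. Q.E.D.

**Lemma 1.4** *Let $\mathcal T$ be a tree on $K$ with last model $M$ and indices in $(\kappa^{+K},\nu)$. Suppose $(M|\nu,F)$ is a mouse, $\mathrm{crit}(F)=\kappa$, $\kappa^{+K}<\nu$, and $W=\mathrm{Ult}(K,F)$ is iterable. Then $F=E^M_\nu$.*

**Proof:** The coiteration of $K$ with $W$ begins with $\mathcal T$, and its indices on the $W$-side exceed $\nu$. By 1.2(c), $i=k\circ i_F$. By Lemma 1.3 no critical point is below $\kappa$. In $W$ the cardinals strong up to $\lambda(F)$ lie below $\kappa$, so (1) gives $\mathrm{crit}(k)\ge\lambda(F)$. The first extender on the main branch from $K$ is therefore compatible with $F$, and so equals $F$. Q.E.D.

**Definition 1.5** Let $\lambda$ be a cardinal of a weasel $W$. A *$\lambda$-hull* of $W$ is the collapse $\widetilde W$ of $\{f(\xi)\mid f\in X,\ \xi<\lambda\}$. Here $X\prec W|\Omega$ is countable, $\lambda\in X$, and $\Omega>\max(\lambda^{+W},\omega_2)$ is a successor cardinal of $W$.

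A ZFC⁻ level $A$ of $W$, of height $\ge\lambda^{+W}$, *absorbs $W$ at $\lambda$* if the following holds for every $\lambda$-hull $\widetilde W$. There is a tree on $A$ with indices $\ge\lambda^{+\widetilde W}$, and an embedding of $\widetilde W$ into a level of its last model which is the identity on $\lambda$.

Every regular cardinal of $\widetilde W$ above $\lambda$ has cofinality $\omega$, since each of the countably many sets $f''\lambda$ is bounded in it. The same holds for the height of $\widetilde W$.

**Lemma 1.6** *Suppose $A$ absorbs $W$ at $\lambda$, and $\pi$ embeds $A$ elementarily into a mouse. Let $E$ be the extender derived from $\pi$ which measures subsets of $[\lambda]^{<\omega}$, with seeds in $[\pi(\lambda)]^{<\omega}$. Then $\mathrm{Ult}(W,E)$ is iterable.*

**Proof:** Given $\widetilde W$, let $k$ be as in the definition and copy the tree by $\pi$. The last copy map $\pi'$ agrees with $\pi$ below $\lambda^{+\widetilde W}$. So for $x\subseteq[\lambda]^{<\omega}$ in $\widetilde W$,
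$$\pi'(k(x))\cap[\pi(\lambda)]^{<\omega}=\pi(x).$$
Hence $[a,f]\mapsto\pi'(k(f))(a)$ embeds $\mathrm{Ult}(\widetilde W,E)$ into a mouse. Every countable substructure of a level of $\mathrm{Ult}(W,E)$ embeds into a level of some such ultrapower. Q.E.D.

## 2 BMM and the core model

### 2.1 Sealed mice

We first need a Σ₁ property which guarantees that a mouse has no false cardinals.

**Definition 2.1** A passive mouse $N$ is *sealed* by $\langle\lambda_m\mid m<\omega\rangle$ if:

- the $\lambda_m$ are increasing limit cardinals of $N$, cofinal in its height;
- a cardinal strong up to some $\lambda_m$ is strong up to all later ones;
- $\mathrm{cf}(\lambda_m^{+N})$ is $\omega$ for even $m$, and $\omega_1$ for odd $m$.

Iteration maps are continuous at successor cardinals, so simple iterates of sealed mice are sealed.

**Lemma 2.2** *For any $\gamma$, some ssp forcing makes a level of $K$ sealed, with $\lambda_0>\gamma$.*

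**Proof:** There is a club class of $\lambda$ such that, in $K$, every cardinal strong up to $\lambda$ is strong. Choose from it strong limit cardinals $\gamma<\lambda_0<\lambda_1<\cdots$ of cofinality $\omega_1$. By 1.2(a), $\lambda_m^{+K}=\lambda_m^+$.

At stage $m$ force with $\mathrm{Col}(\omega_1,\lambda_m)$, which yields CH and $\lambda_m^+=\omega_2$. If $m$ is even, follow this by Namba forcing. All these steps are subcomplete. So their revised countable support iteration is subcomplete, and hence ssp [7]. It seals $K|\sup_m\lambda_m$. Q.E.D.

**Lemma 2.3** *Let $M$ be $K$ or a ZFC⁻ mouse. Let $\mathcal T$ be a tree on $M$ with last model $W$ and indices below $\theta$, where $W|\theta$ is sealed by $\langle\lambda_m\rangle$. Then:*

(i) *$\mathcal T$ is simple, and the cardinals of $W|\theta$ are cardinals of $W$.*

(ii) *If $\beta_m$ is least with $i^{\mathcal T}(\beta_m)\ge\lambda_m$, then $\mathrm{cf}(\beta_m^{+M})=\mathrm{cf}(\lambda_m^{+W})$.*

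**Proof:** Fix $\lambda=\lambda_m$. Suppose $\mathcal T$ uses $E$, the top extender of the level $R_E$, and $\mathrm{crit}(E)<\lambda<\lambda(E)$. Then $\rho_1(R_E)<\lambda$. For otherwise $\mathrm{crit}(E)$ is strong up to $\lambda$, hence up to $\theta$, contrary to 1.1(a).

*Claim.* If $R$ is a level of a model of $\mathcal T$, $\lambda$ is an $R$-cardinal, and $\rho_{n+1}(R)\le\lambda<\rho_n(R)$, then $\mathrm{cf}(\lambda^{+R})=\mathrm{cf}(\rho_n(R))$.

We induct along $\mathcal T$. If $R$ is $(n+1)$-sound, use 1.1(c). Otherwise $R$ arises from an $(n+1)$-sound mouse by $n$-ultrapowers along the end of a branch. Let $R'$ be the first model there after which all critical points are $\ge\lambda$. Both cofinalities are the same for $R'$ as for $R$.

If $R'$ is sound above $\lambda$, use 1.1(c) again. If not, $R'$ is an ultrapower by some $E$ with $\mathrm{crit}(E)<\lambda<\lambda(E)$, and it is sound above $\lambda(E)$. Then
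$$\mathrm{cf}(\rho_n(R'))=\mathrm{cf}(lh(E))=\mathrm{cf}(\lambda^{+R'}).$$
The first equality is 1.1(c), and the second is the induction hypothesis for $R_E$. This proves the Claim.

If (i) fails, there is a least level $R$ of $W$, of height $\ge\theta$, with $\rho_{n+1}(R)<\theta\le\rho_n(R)$ for some $n$. The Claim makes $\mathrm{cf}(\lambda_m^{+R})$ eventually constant, a contradiction.

For (ii), let $M'$ be the first model on the main branch after which all critical points are $\ge\lambda$, and let $i:M\to M'$. Put $\lambda'=\lambda(E)$ if $M'$ is an ultrapower by an $E$ as above, and $\lambda'=\lambda$ otherwise. By the Claim, $\mathrm{cf}(\lambda'^{+M'})=\mathrm{cf}(\lambda^{+W})$. Also $\beta=\beta_m$ is least with $i(\beta)\ge\lambda'$.

Every ordinal below $\lambda'^{+M'}$ is $i(f)(a)$ for some $f\in M|\beta^{+M}$ and $a\in[\lambda']^{<\omega}$. For $\epsilon<\beta^{+M}$, those obtained from $f\in M|\epsilon$ are bounded, because $i''\beta\subseteq\lambda'$. This gives a monotone cofinal map from $\beta^{+M}$ to $\lambda'^{+M'}$. Q.E.D.

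### 2.2 A parameter for the strong cardinals

For $\mu\le\omega_2$ let $\eta_\mu=\sup(\{\omega\}\cup\{\kappa^{+K}\mid\kappa<\mu\text{ is strong in }K\})$.

**Definition 2.4** Let $\eta=\eta_\mu$.

(i) A *base* for $\eta$ is a level $B=K|\gamma$, with $\eta<\gamma<\omega_2$, such that for each strong $\kappa<\eta$ some proper level of $B$ absorbs $K$ at $\kappa$.

(ii) A *$B$-mouse* is a mouse $M$ which has $K|\eta$ as a cardinal segment, and such that $B$ embeds elementarily, fixing $\eta+1$ pointwise, into a proper level of $M$. If $M$ has a top extender $F$, this level must lie below $\lambda(F)$.

(iii) A mouse is *good* if it embeds into a $B$-mouse, fixing $\eta+1$ pointwise. A passive mouse is *tall* if every strong cardinal of $K$ below $\eta$ is strong in it.

(iv) An extender $E$ is *low* if $\mathrm{crit}(E)<\eta<lh(E)$.

The properties in (ii) and (iii) are Σ₁ in parameters from $H(\omega_2)$. They are preserved by simple trees above $\eta$. By 1.1(b), a low extender has critical point at most some strong cardinal below $\eta$.

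We shall compare $K$, $N$ and $P$ simultaneously by least disagreement. We stop when the model on the $N$-side or the $P$-side is a level of the other two. As usual, one of $N,P$ has then been iterated simply to a level of the other two last models.

**Lemma 2.5** *Let $N$ be good and tall, and let $P$ be good. In this comparison, any low extender that is used is used on the $K$-side and the $N$-side, and not on the $P$-side. So none is used if $P$ is also tall, or if $N$ is compared with $K$ alone.*

**Proof:** Let $F$ be a low extender at the current index on the $N$-side or $P$-side. Copy that tree to a $B$-mouse $M$, and let $F'$ be the image of $F$. Then $F'$ applies to $M$. Choose a strong $\kappa<\eta$ with $\kappa\ge\mathrm{crit}(F)$, and a level $A$ of $B$ absorbing $K$ at $\kappa$. Apply Lemma 1.6 to the composition $A\to M\to\mathrm{Ult}(M,F')$. It follows that $\mathrm{Ult}(K,F')$ is iterable, and hence so is $\mathrm{Ult}(K,F)$. By Lemma 1.4, $F$ is also on the $K$-side.

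Now suppose a low $E$ is used, and that it is absent from the $N$-side. By (1), $\kappa=\mathrm{crit}(E)$ is strong in $K$. Earlier low extenders were all used on the $K$-side, so by 1.1(a) their critical points exceed $\kappa$.

Discard the $P$-side and continue the other two by least disagreement. By the first paragraph the $N$-side uses no further low extender. The $K$-side applies $E$ to $K$, so its final main branch consists of extenders from this two-sided phase. The usual comparison argument therefore shows that the $N$-side ends simply, in a level of the last model on the $K$-side. That level has height above $lh(E)$, and $\kappa$ is strong in it. This contradicts 1.1(a).

Finally, an extender present on all three sides is not a disagreement. Q.E.D.

The next lemma bounds the hulls of $K$ in the mouse order.

**Lemma 2.6** (BMM) *For every strong $\kappa<\omega_2$ of $K$, some $K|\gamma$ with $\kappa^{+K}<\gamma<\omega_2$ absorbs $K$ at $\kappa$.*

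**Proof:** By induction there is a base $B$ for $\eta_\kappa$, and we use Definition 2.4 for these. By Lemma 2.2 and BMM there is a tall sealed mouse $N\in H(\omega_2)$ with $B$ as a level, $K|\kappa$ as a cardinal segment, and $\lambda_0>\kappa$.

Let $\widetilde K$ be a $\kappa$-hull of $K$. It is good and tall. Compare $K,\widetilde K,N$. By (1), an extender with critical point below $\kappa$ would be low. So by Lemma 2.5 the comparison is above $\kappa$.

Suppose $N$ iterates simply to a level of the iterate of $\widetilde K$. Lemma 2.3 then gives $\beta_1\ge\kappa$ with $\mathrm{cf}(\beta_1^{+\widetilde K})=\omega_1$. This is impossible in a $\kappa$-hull. Hence $\widetilde K\le^*N$.

By 1.2(b) and Löwenheim–Skolem, $N\le^*K|\gamma'$ for some $\gamma'<\omega_2$. So every $\kappa$-hull is $\le^*K|\gamma'$. It follows that $\kappa^{+K}\le\gamma'$, since otherwise $K|\gamma'$ would be a proper level of a $\kappa$-hull.

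Choose $K|\gamma\prec K|\omega_2$ with $\gamma<\omega_2$ above $\gamma'$ and $B$. It is good and tall, so the comparison of $K,\widetilde K,K|\gamma$ is again above $\kappa$. Its indices are $\ge\kappa^{+\widetilde K}$. As $\widetilde K<^*K|\gamma$, it is $\widetilde K$ that iterates simply to a level of the other side. Q.E.D.

### 2.3 Capping a hull

From now until Theorem 2.11 assume BMM, and suppose that *the strong cardinals of $K$ below $\omega_2$ are bounded in $\omega_2$*. By Lemma 2.6, $\eta=\eta_{\omega_2}$ is below $\omega_2$ and has a base $B$. Fix these.

**Definition 2.7** Let $N$ be a ZFC⁻ mouse whose largest cardinal $\lambda$ is a limit cardinal.

(i) For $\zeta<\lambda$, a mouse $P$ of degree $n$ *collapses $N$ over $\zeta$* if:

- $P|\lambda^{+P}=N$ and $\lambda<\rho_n(P)$;
- $P=\mathrm{Hull}_{n+1}(\lambda\cup q)$ for some finite $q$;
- every $E$ on $P$ with $\mathrm{crit}(E)<\lambda<lh(E)$ has $\mathrm{crit}(E)<\zeta$.

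(ii) Let $\pi:\bar N\to X\prec N$ be the inverse collapse of a countable $X$, with $\pi(\bar\eta)=\eta<\lambda$. A map *respects* $\pi$ if it agrees with $\pi$ on subsets of $\bar\eta$. A good mouse $M$ *caps* $X$ if some $P$ embeds into $M$ respecting $\pi$, and $P$ collapses over $\bar\eta$ the last model of a simple tree on $\bar N$ above $\bar\eta$.

A simple tree on $N$ has all its indices below the final image of $\lambda$. If it is above $\zeta$, we can apply it at degree $n$ to a $P$ as in (i). The result collapses the last model of the tree over $\zeta$. The tree also applies to any ZFC⁻ mouse having $N$ as a cardinal segment.

Let $R$ have degree $n$, with $\bar\eta<\rho_n(R)$ and the same subsets of $\bar\eta$ as $\bar N$. Write $R^\pi$ for the $n$-ultrapower of $R$ formed from functions on $\bar\eta$ and seeds $\xi<\eta$, as measured by $\pi$. If $\sigma:R\to M$ respects $\pi$, then $[\xi,f]\mapsto\sigma(f)(\xi)$ embeds $R^\pi$ into $M$ and fixes $\eta+1$ pointwise.

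**Lemma 2.8** *Let $M$ cap $X$, with $\pi,\bar N$ as above. Let $R$ be a ZFC⁻ mouse which embeds elementarily, respecting $\pi$, into a tall $B$-mouse. Suppose a simple iterate of $\bar N$ above $\bar\eta$ is a cardinal segment of $R$. Then $R^\pi\le^*M$.*

**Proof:** Let $P$ witness that $M$ caps $X$. We have two simple iterates of $\bar N$. By the Dodd–Jensen lemma they coiterate simply to a common model, with commuting maps. By Lemma 1.3 this coiteration is above $\bar\eta$. Apply the two trees to $P$ and $R$, and copy them to the target mice. After this replacement we may assume that $P$ collapses a cardinal segment $N_0$ of $R$.

Now $R^\pi$ is good and tall, and $N_1=N_0^\pi$ is a cardinal segment of it. Let $\lambda$ be the largest cardinal of $N_1$. We find a good $P_1\le^*M$ which collapses $N_1$ over $\eta$.

If $P^\pi$ is a premouse, it serves. The only exception arises when $P$ has degree 0, its top extender has critical point below $\bar\eta$, and $\pi$ is discontinuous at the successor of that point. The top predicate $F$ of $P^\pi$ then measures only the subsets of $\kappa=\mathrm{crit}(F)$ lying in $K|\beta$, for some $\beta<\kappa^{+K}$.

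In that case we make the usual replacement of a protomouse [8]. Let $Q$ be the least level of $K$ of height $\ge\beta$ that projects to $\kappa$, say $\rho_{m+1}(Q)=\kappa<\rho_m(Q)$. Put $P_1=\mathrm{Ult}_m(Q,F)$. It agrees with $P^\pi$ below the height of the latter. Since $Q$ is sound and $F$ is generated by $\lambda$ and finitely many further ordinals, $P_1=\mathrm{Hull}_{m+1}(\lambda\cup q)$ for some finite $q$. Finally, $P_1$ embeds into the proper level $i_{F'}(Q)$ of $M$, where $F'$ is the top extender of $M$. This gives goodness and the condition on overlapping extenders.

Compare $K,R^\pi,P_1$. By Lemma 2.5 the $P_1$-side uses no low extender. The process begins with the comparison of $K$ with $N_1$, which is simple on the $N_1$-side and carries $P_1$ and $R^\pi$ along. Keep the names $P_1,N_1,\lambda$ for the images at the end of this phase. From then on all indices are $\ge On\cap N_1$, and the $P_1$-side is above $\lambda$.

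Some $a\subseteq\lambda$ is definable over $P_1$, at the level just beyond its degree, but is not in $P_1$. Suppose $P_1$ iterates simply to a level of the last model on the $R^\pi$-side. Then $a$ is definable over that level. No level above $N_1$ on that side projects to $\lambda$, so $a\in N_1\subseteq P_1$, a contradiction. Hence $R^\pi\le^*P_1\le^*M$. Q.E.D.

Fix a limit cardinal $\lambda\ge\omega_2$ of $K$ such that

(2) *every cardinal strong up to $\lambda$ is below $\eta$.*

The least strong cardinal $\ge\omega_2$ will do if there is one. Otherwise any sufficiently closed cardinal will do. Put $K_1=K|\lambda^{+K}$ and $K_2=K|\lambda^{++K}$.

**Lemma 2.9** *Let $Z\prec K_1$ have size $\omega_1$, with $B\cup\{B\}\subseteq Z$ and $\mathrm{cf}(\sup(Z\cap On))=\omega_1$. Let $N_Z$ be its collapse. Then some simple iterate of $N_Z$ above $\eta$ is collapsed over $\eta$ by a level of the last model of a tree on $K$. The indices of that tree lie between $On\cap B$ and $\omega_2$.*

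**Proof:** $N_Z$ is good and tall. So its comparison $(\mathcal T,\mathcal U)$ with $K$ uses no low extender. Let $N_1$ be the last model of $\mathcal U$, with largest cardinal $\lambda_1$. Then $|N_1|=\mathrm{cf}(On\cap N_1)=\omega_1$, all indices are below $\lambda_1$, and (2) holds of $\lambda_1$.

In the last model of $\mathcal T$, look for the least level $P$ of height $\ge On\cap N_1$ of the form $\mathrm{Hull}_{n+1}(\lambda_1\cup q)$, and take $n$ least. There is such a level if the main branch drops. By (2) and 1.1(b), $P$ collapses $N_1$ over $\eta$ unless $n=0$ and its top extender has critical point in $[\eta,\lambda_1)$.

In that event, extend the tree by this extender and look again. The extender is generated by $\lambda_1$ and finitely many further ordinals, so $P$ again exists if the new branch drops. By 1.1(a) the critical points of these extra extenders decrease, and the process stops.

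So if the lemma fails, we obtain a simple iteration $i:K\to W$ above $\eta$, with $N_1$ a cardinal segment of $W$.

*Claim.* $N_1$ absorbs $W$ at $\lambda_1$.

Let $\widetilde W$ be a $\lambda_1$-hull of $W$. It is good and tall. The ordinal $\tau=\lambda_1^{+\widetilde W}$ has cofinality $\omega$, so a proper level of $N_1$ collapses $\tau$. Compare $K$ with $\widetilde W$. This begins with the original $\mathcal T$ and uses no low extender. By (1) and (2), the $\widetilde W$-side is above $\lambda_1$. Since $\tau$ is a cardinal on that side, the rest of the $K$-side lives on the level collapsing $\tau$. It too is above $\lambda_1$, so it is a tree on $N_1$. This proves the Claim.

Copy $\mathcal U$ to $K$ by the inverse collapse of $Z$. We get a tree $\mathcal U^*$ with map $i^*:K\to K^*$, and an elementary $\pi^*:N_1\to i^*(K_1)$. Put $\lambda^*=i^*(\lambda)$. By Lemma 1.6, $\pi^*\restriction\lambda_1+1$ extends to $\tilde\pi:W\to W'$, where $W'$ is iterable and $W'|\lambda^*=K^*|\lambda^*$. Let $j=\tilde\pi\circ i$. Then $j\restriction\eta$ is the identity, and
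$$\mathrm{ran}(j)\cap\lambda^*\subseteq\mathrm{ran}(\pi^*).$$

The coiteration of $K$ with $W'$ begins with $\mathcal U^*$, and afterwards its indices exceed $\lambda^*$. By 1.2(c) and Lemma 1.3 it uses no low extender. So by (1) and (2) the remainder is above $\lambda^*$. Now 1.2(c) gives $j\restriction\lambda=i^*\restriction\lambda$. Thus $\mathrm{ran}(j)\cap\lambda^*$ has size at least $\omega_2$, whereas $\mathrm{ran}(\pi^*)$ has size $\omega_1$. Q.E.D.

### 2.4 The descent

Let $\chi$ be a large regular cardinal. For countable $Y\prec H(\chi)$ containing the objects fixed so far, let $\pi$ be the inverse collapse, and let bars denote preimages under $\pi$. Put $K_Y=\bar K_2^{\,\pi}$.

A *bound* is a function $h$ from $\omega_1$ to mice in $H(\omega_2)$ such that $K_Y\le^*h(Y\cap\omega_1)$ for club many $Y$.

**Lemma 2.10** *There is a bound. For every bound $h$ there is a bound $h'$ with $h'(\delta)<^*h(\delta)$ for club many $\delta$.*

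**Proof:** We prove the second sentence. For the first, delete all mention of $h$.

Let $\mathcal S$ be the set of countable $X\prec K_1$ that are capped by some $M<^*h(X\cap\omega_1)$.

*Claim 1.* For every stationary $S\subseteq\omega_1$, the set $\{X\in\mathcal S\mid X\cap\omega_1\in S\}$ is stationary.

Let $f:[K_1]^{<\omega}\to K_1$. Since $\mathrm{cf}(\lambda^{+K})\ge\omega_2$, there is $Z\supseteq\omega_1$ as in Lemma 2.9 which is closed under $f$. Let $\mathcal T$ and $P$ be the tree on $K$ and the collapsing level that the lemma provides. Regard $\mathcal T$ as a tree on $K_1$.

Choose $Y$ in the club for $h$, containing all these objects, with $\delta=Y\cap\omega_1\in S$. Put $X=Y\cap Z$. It is closed under $f$, and its collapse is $\bar N_Z$. The mouse $\bar P$ collapses, over $\bar\eta$, a simple iterate of $\bar N_Z$ above $\bar\eta$.

Use the ultrapower map $\bar K_2\to K_Y$ to copy $\bar{\mathcal T}$ to a tree on a proper level of $K_Y$. The last copy map embeds $\bar P$, respecting $\pi$, into a level $M$ of the last model. Thus $M<^*K_Y\le^*h(\delta)$. Copying further along $K_Y\to K_2$ gives a tree on $K_1$ with indices above $B$, so $M$ is good. Hence $X\in\mathcal S$, proving Claim 1.

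By Feng and Jech [3], an ssp forcing adds a continuous $\omega_1$-chain through $\mathcal S$ with union $K_1$. Follow it by the forcing of Lemma 2.2. In the extension the following statement is witnessed by a level of $K$:

> There are a tall sealed mouse $N^+$, with $B$ as a level and $K|\eta$ as a cardinal segment; a cardinal segment $N=N^+|\nu^{+N^+}$, where $\nu>\eta$ is a limit cardinal of $N^+$; a club $C\subseteq\omega_1$; a continuous chain $\langle X_\delta\mid\delta\in C\rangle$ of countable elementary substructures with union $N$; and a function $h'$ from $\omega_1$ to mice, such that for $\delta\in C$, $h'(\delta)$ caps $X_\delta$ and $h'(\delta)<^*h(\delta)$.

This is Σ₁ in $\omega_1$, $\eta$, $B$, $h$ and the set of strong cardinals of $K$ below $\eta$. By BMM it has witnesses in $H(\omega_2)^V$. Fix them.

*Claim 2.* $h'$ is a bound.

Compare $K$ with $N^+$. By Lemma 2.5 the comparison is above $\eta$. By Lemma 2.3 the $K$-side is simple, say $i:K\to W$, and the cardinals of the final iterate of $N^+$ are cardinals of $W$.

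On the $N^+$-side, take the first non-dropping stage after which no index is below the height of the current image $N_1$ of $N$. The tree up to that stage is a simple tree on $N$. Also $N_1$ is a cardinal segment of $W$, of height below $\omega_2$. So it is a cardinal segment of $R=i(K_2)$, which is a tall $B$-mouse.

Let $Y$ contain all these objects and let $\delta=Y\cap\omega_1$. Then $\delta\in C$ and $Y\cap N=X_\delta$. Lemma 2.8 gives $\bar R^\pi\le^*h'(\delta)$. As $i$ fixes $\eta+1$ pointwise, it induces an embedding of $K_Y$ into $\bar R^\pi$. So $K_Y\le^*h'(\delta)$. Q.E.D.

**Theorem 2.11** *Assume BMM and $\neg0^{\rm hg}$. Then $\omega_2^V$ is an inaccessible limit of strong cardinals in $K$.*

**Proof:** If the strong cardinals were bounded in $\omega_2$, Lemma 2.10 would give bounds $h_n$ with $h_{n+1}<^*h_n$ on a club, for each $n$. Any $\delta$ in all these clubs contradicts the wellfoundedness of $<^*$. So $\omega_2$ is a limit of strong cardinals in $K$, and it is regular there. Q.E.D.

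## 3 The lower bound is exact

### 3.1 One step

**Definition 3.1** A *semiproper pair* $(\mathbb B,I)$ consists of an ssp complete Boolean algebra and a proper $\omega_2$-complete ideal on it, with the following property. For large $\chi$, countable $X\prec H(\chi)$ containing the pair, and $b\in X\cap\mathbb B\setminus I$, some $c\le b$ with $c\notin I$ forces $X[\dot G]\cap\omega_1=X\cap\omega_1$.

Elements outside $I$ are *positive*. Complements of elements of $I$ are *large*. A semiproper algebra forms such a pair with $I=\{0\}$.

Below, $\varphi$ ranges over Σ₁ statements about $(H(\omega_2),\in,NS_{\omega_1})$ with a subset of $\omega_1$ as parameter. These persist to ssp extensions.

**Lemma 3.2** *Let $\mu$ be strong. Suppose a complete algebra $\mathbb R$ forces $\varphi$ and preserves stationary subsets of $[2^\mu]^\omega$. Then there is a semiproper pair $(\mathbb B,I)$ with $\mathbb B\subseteq V_{\mu+1}$ forcing $\varphi$.*

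**Proof:** Let $D$ be the set of ssp complete algebras in $V_\mu$ forcing $\varphi$. Take $j:V\to M$ with critical point $\mu$, strong enough that $\mathbb R\in j(D)$. Let $\mathbb B=\prod_{\mathbb S\in D}\mathbb S$, which is ssp and forces $\varphi$. The map $e(b)=j(b)(\mathbb R)$ is a $\mu$-complete homomorphism into $\mathbb R$. Let $I$ be its kernel.

Let $A$ consist of the countable ordinals, the elements of $\mathbb B$, and the partitions of unity $\vec a=\langle a_\xi\mid\xi<\omega_1\rangle$ in $\mathbb B$. Then $|A|\le2^\mu$. For countable $x\subseteq A$ put
$$g_x=\bigwedge_{\vec a\in x}\ \bigvee_{\xi\in x\cap\omega_1}a_\xi .$$
It suffices to show that for club many $x$, $b\wedge g_x$ is positive for all positive $b\in x$.

Otherwise one positive $b$ fails for a stationary set $S$ of $x$. Let $H\ni e(b)$ be generic for $\mathbb R$. Since $S$ remains stationary, some $x\in S$ is closed under the map sending $\vec a$ to the $\xi$ with $e(a_\xi)\in H$. Then $e(b\wedge g_x)\in H$, a contradiction. Q.E.D.

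### 3.2 The iteration

Let $\kappa$ be the least inaccessible limit of strong cardinals. We define $\mathbb P_\beta$ for $\beta\le\kappa$, with names for semiproper pairs $(\mathbb B_\gamma,I_\gamma)$.

A *sequence on* $[\alpha,\beta)$ is a function $p\in V$ such that each $p(\gamma)$ is a canonical $\mathbb P_\gamma$-name for a nonzero element of $\mathbb B_\gamma$. Its *support*, in the extension, is the set of $\gamma$ where $p(\gamma)$ is not large.

- $p$ is *thin* if there are $\mathbb P_\gamma$-names for integers (*labels*), forced to be distinct at distinct points $\gamma$ of the support. For $\beta=\kappa$ we also require that a fixed ordinal below $\kappa$ is forced to bound the support.
- $p$ is *pure* if it is thin and every $p(\gamma)$ is forced to be positive.
- $p$ is *large* if every $p(\gamma)$ is forced to be large.

$\mathbb P_\beta$ consists of the thin sequences on $[0,\beta)$ with all but finitely many terms forced to be positive, ordered as usual.

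Let $\mu_\gamma$ be the least strong cardinal above the rank of $\mathbb P_\gamma$ and all earlier $\mu_{\gamma'}$. It remains strong in $V[G_\gamma]$. At even stages a bookkeeping function presents a statement $\varphi$, so that every statement arising in some $V[G_\alpha]$ is eventually presented. If Lemma 3.2 applies to $\varphi$ and $\mu_\gamma$, use the pair it gives. In all other cases, and at odd stages, use $\mathrm{Col}(\omega_1,2^{\mu_\gamma})$ with the trivial ideal.

For limit $\beta<\kappa$, $\sup_{\gamma<\beta}\mu_\gamma$ is singular, by the minimality of $\kappa$. So $\mathrm{cf}(\beta)\le\omega_1$ is forced at some stage before $\beta$.

A generic *obeys* $p$ if it contains the value of every $p(\gamma)$. Working in $V[G_\alpha]$, we say a sequence on $[\alpha,\beta)$ *forces* $\psi$ if $\psi$ holds for every generic extending $G_\alpha$ that obeys it. Pure sequences are closed under concatenation, under meets with large sequences, and under mixing over $\mathbb P_\alpha$. Large sequences are closed under mixing and under meets of $\omega_1$ many.

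**Lemma 3.3** *In $V[G_\alpha]$, let $\psi$ be a statement about $V[G_\beta]$. Either a pure sequence on $[\alpha,\beta)$ forces $\psi$, or a large one forces $\neg\psi$. Consequently every pure sequence has a pure strengthening which decides a given name for a countable ordinal.*

**Proof:** Let $\psi_\gamma$ say that in $V[G_\gamma]$ some pure sequence on $[\gamma,\beta)$ forces $\psi$. By mixing, one pure $s_\gamma$ witnesses $\psi_\gamma$ whenever it holds. Let $b_\gamma\in\mathbb B_\gamma$ be the Boolean value of $\psi_{\gamma+1}$. If $b_\gamma$ is positive then $\psi_\gamma$ holds. Let $u(\gamma)=-b_\gamma$ if $b_\gamma\in I_\gamma$, and $u(\gamma)=1$ otherwise.

Assume $\neg\psi_\alpha$. By induction, $u\restriction\gamma$ forces $\neg\psi_\gamma$. Successor steps are immediate. At a limit $\gamma$, any condition $t$ forcing $\psi_\gamma$ is pure on some $[\gamma',\gamma)$. That part of $t$, followed by $s_\gamma$, would witness $\psi_{\gamma'}$. Taking $\gamma=\beta$ gives the first assertion.

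For the second, apply the first to "$\dot G$ obeys $p$ and $\dot\xi=\xi$" for each $\xi<\omega_1$. If none were purely forced, the meet of $p$ with $\omega_1$ large sequences would force a contradiction. Q.E.D.

For $N\prec H(\chi)^V$ containing the iteration and $\gamma$, write $N_\gamma=N[G_\gamma]\cap V$.

**Lemma 3.4** *Let $\alpha\le\beta<\kappa$.*

(i) *In $V[G_\alpha]$, let $N=N_\alpha$ be countable and contain $\beta$ and a pure $p$ on $[\alpha,\beta)$. Then some pure strengthening $q$ of $p$ forces $N_\beta\cap\omega_1=N\cap\omega_1$. If $\mathrm{cf}(\beta)=\omega_1$, $q$ can be taken large on a final segment.*

(ii) *$V[G_\beta]$ is an ssp extension of $V[G_\alpha]$.*

**Proof:** We induct on $\beta$. By mixing, instances of (i) on adjacent intervals compose. So successor steps follow from Definition 3.1.

Let $\beta$ be a limit. By composing, we may assume that $N[G_\alpha]$ contains an increasing cofinal map $c$ from $\omega$ or $\omega_1$ into $\beta$. Put $\delta=N\cap\omega_1$ and $\beta^*=\sup(N\cap\beta)$. Choose $\alpha=\alpha_0<\alpha_1<\cdots$ in $N$, cofinal in $\beta^*$. List the $\mathbb P_\beta$-names in $N$ for countable ordinals as $\dot\xi_n$, each infinitely often.

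In $V[G_{\alpha_n}]$, using a fixed wellorder of $H(\chi)^V$, choose:

- a pure $p_n\in N_{\alpha_n}$ on $[\alpha_n,\beta)$ which strengthens the tail of $p_{n-1}$ (where $p_{-1}=p$) and decides $\dot\xi_n$;
- $q_n$ on $[\alpha_n,\alpha_{n+1})$, given by (i) for $N_{\alpha_n}$ and $p_n\restriction\alpha_{n+1}$.

Let $q(\gamma)$ name $q_n(\gamma)$ for $\alpha_n\le\gamma<\alpha_{n+1}$. For $\gamma\ge\beta^*$ let it name the meet of those $p_n(\gamma)$ which are large. Pairing $n$ with the labels of $q_n$ shows that $q$ is pure.

Let $G$ obey $q$. Then $N_{\alpha_n}\cap\omega_1=\delta$ for all $n$, so $p_n$ forces $\dot\xi_n<\delta$. Also $G$ obeys each $p_n$ below $\beta^*$. It remains to see that every $p_n(\gamma)$ is large for $\gamma\ge\beta^*$. We may assume $\mathrm{dom}(c)=\omega_1$.

Let $\gamma$ be the least counterexample, say with label $k$ in the support of $p_n$. Consider the name for the least $\zeta$ such that $c(\zeta)$ exceeds the point with label $k$ in that support (0 if there is none). Over $G_{\alpha_n}$ it is equivalent to some $\dot\xi_m$ with $m\ge n$. Since $G_\gamma$ obeys $p_m\restriction\gamma$, it extends to a generic obeying $p_m$. There $\dot\xi_m<\delta$, so $\gamma<\beta^*$, a contradiction. This proves (i).

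For (ii), let $S$ be stationary in $V[G_\alpha]$, let $t\in\mathbb P_\beta/G_\alpha$, and let $\dot f$ name a map from $\omega_1$ to $\omega_1$. Then $t$ is pure on some $[\gamma,\beta)$ with $\gamma\ge\alpha$. In $V[G_\gamma]$, where $S$ is still stationary, take $N=N_\gamma$ containing $t,\dot f$ with $N\cap\omega_1\in S$. By (i), an extension of $t$ forces $N\cap\omega_1$ to be closed under $\dot f$. Q.E.D.

**Lemma 3.5** *Every subset of $\omega_1^V$ in $V[G_\kappa]$ lies in some $V[G_\gamma]$ with $\gamma<\kappa$. Hence $V[G_\kappa]$ is an ssp extension of every $V[G_\alpha]$.*

**Proof:** Any condition is large on some $[\alpha,\kappa)$. Work in $V[G_\alpha]$. Given $\psi$, let $\psi_\gamma$ now say that some *large* sequence on $[\gamma,\kappa)$ forces $\psi$. By mixing, a large sequence forces $\psi_\gamma\to\psi$. We claim that, for some $\gamma$, a large sequence forces the converse.

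If not, Lemma 3.3 gives pure $p_\gamma$ forcing $\psi\wedge\neg\psi_\gamma$, for every $\gamma$. When $\mathrm{cf}(\gamma)=\omega_1$, Lemma 3.4 lets us take $p_\gamma$ large on some $[\gamma^*,\gamma)$. By Fodor's lemma there are $\gamma<\gamma'$ with the same $\gamma^*$ and the same restriction below $\gamma^*$, such that $p_\gamma$ is large from $\gamma'$ on. Then $p_\gamma\restriction\gamma'$ forces $\psi_{\gamma'}$, while $p_{\gamma'}\restriction\gamma'$ forces its negation. But their coordinatewise meet is pure, a contradiction.

Apply the claim to each statement "$\xi\in\dot A$" for $\xi<\omega_1$. Meet the resulting large sequences with the given condition. This forces $\dot A$ to be computable from an initial part of the generic. Q.E.D.

**Theorem 3.6** *BMM⁺⁺ holds in $V[G_\kappa]$.*

**Proof:** Suppose an ssp $\mathbb Q\in V[G_\kappa]$ forces $\varphi$. By Lemma 3.5, $\varphi$ was presented at some stage $\gamma$.

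Suppose Lemma 3.2 did not apply there. Over $V[G_\gamma]$, the rest of the iteration followed by $\mathbb Q$ forces $\varphi$ below a suitable condition. This forcing is $\mathrm{Col}(\omega_1,2^{\mu_\gamma})$ followed by an ssp forcing. The collapse turns each stationary subset of $[2^{\mu_\gamma}]^\omega$ into a stationary subset of $\omega_1$, so the whole forcing preserves such sets. Thus Lemma 3.2 did apply.

So $\varphi$ holds in $V[G_{\gamma+1}]$, and by Lemma 3.5 it persists to $V[G_\kappa]$. Q.E.D.

**Theorem 3.7** *BMM, BMM⁺⁺ and the existence of an inaccessible limit of strong cardinals are equiconsistent over ZFC.*

**Proof:** Assume BMM. If $0^{\rm hg}$ exists, iterating its top extender through the ordinals leaves an inner model with an inaccessible limit of strong cardinals. If not, $K$ is such a model by Theorem 2.11. Theorem 3.6 gives the converse. Q.E.D.

This answers both of Schindler's questions.

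**Corollary 3.8** *BMM implies that $0^{\P}$ exists. If BMM is consistent, it does not imply that there is an inner model with a Woodin cardinal.*

**Proof:** Either $0^{\rm hg}$ exists or $K$ has two strong cardinals, and both give $0^{\P}$. An inner model with a Woodin cardinal yields a set model with an inaccessible limit of strong cardinals, and so the consistency of BMM. Now apply Gödel's second theorem. Q.E.D.

*Question 1:* Does Theorem 2.11 hold if $\neg0^{\rm hg}$ is weakened to "there is no inner model with a Woodin cardinal"?

We expect that it does, although our proof uses almost linearity throughout.

*Question 2:* What is the consistency strength of BMM restricted to parameters from $H(\omega_1)\cup\{\omega_1\}$?

## References

[1] J. Bagaria. Bounded forcing axioms as principles of generic absoluteness. *Arch. Math. Logic* 39, 2000.

[2] B. Claverie and R. Schindler. Woodin's axiom (∗), bounded forcing axioms, and precipitous ideals on ω₁. *J. Symbolic Logic* 77, 2012.

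[3] Q. Feng and T. Jech. Projective stationary sets and a strong reflection principle. *J. London Math. Soc.* 58, 1998.

[4] M. Foreman and M. Magidor. Mutually stationary sequences of sets and the non-saturation of the non-stationary ideal on $P_\kappa(\lambda)$. *Acta Math.* 186, 2001.

[5] M. Gitik. Prikry-type forcings. In *Handbook of Set Theory*. Springer, 2010.

[6] M. Goldstern and S. Shelah. The bounded proper forcing axiom. *J. Symbolic Logic* 60, 1995.

[7] R. B. Jensen. Subcomplete forcing and $\mathcal L$-forcing. In *E-recursion, Forcing and C\*-algebras*. World Scientific, 2014.

[8] W. J. Mitchell, E. Schimmerling and J. R. Steel. The covering lemma up to a Woodin cardinal. *Ann. Pure Appl. Logic* 84, 1997.

[9] E. Schimmerling and J. R. Steel. The maximality of the core model. *Trans. Amer. Math. Soc.* 351, 1999.

[10] R. Schindler. The core model for almost linear iterations. *Ann. Pure Appl. Logic* 116, 2002.

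[11] R. Schindler. Bounded Martin's Maximum is stronger than the Bounded Semi-proper Forcing Axiom. arXiv:math/0305047.

[12] S. Shelah. A more general iterable condition ensuring ℵ₁ is not collapsed. arXiv:math/0404221.

[13] J. R. Steel. *The Core Model Iterability Problem*. Lecture Notes in Logic 8. Springer, 1996.

[14] P. D. Welch. Stably measurable cardinals. arXiv:1901.05551.

[15] W. H. Woodin. *The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal*. de Gruyter, 1999.

[16] M. Zeman. *Inner Models and Large Cardinals*. de Gruyter, 2002.

[17] S. Zoble. Bounded Martin's Maximum with many witnesses. arXiv:0812.1330.
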